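# Elementary first-order model checking: dense graph classes, and the exact tower height for pathwidth

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Put $\exp_0(x)=x$ and $\exp_{h+1}(x)=2^{\exp_h(x)}$. A function is *elementary* if it is bounded by some $\exp_h$. A graph class $\mathcal C$ is *elementarily fpt* if, for some $h$, one can decide whether an $n$-vertex graph in $\mathcal C$ satisfies a first-order sentence $\varphi$ in time $\exp_h(|\varphi|)\,n^{O(1)}$.

Let $T_{d,m}$ be the complete $m$-ary tree of height $d$. A formula $\psi(x,y)$ *draws* a graph $H$ in a graph $G$ if, for some choice of unary predicates on $G$, the graph defined by $\psi$ contains $H$ as an induced subgraph.

* $\mathcal C$ has **bounded tree rank** if there are $d$ and $f$ such that, for all $r$, no graph in $\mathcal C$ contains a $({\le}r)$-subdivision of $T_{d,f(r)}$ as a subgraph.
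* $\mathcal C$ has **bounded rank** if there are $d$ and $f$ such that, for all $k$, no formula of length at most $k$ draws $T_{d,f(k)}$ in a graph of $\mathcal C$. Equivalently, for some $d$, the class does not transduce all trees of height $d$.

If $f$ can be chosen elementary, we speak of **bounded elementary tree rank** and **bounded elementary rank**.

### Previous results

Lampis [L] proved that graphs of pathwidth $p$ are elementarily fpt, with a tower of height about $16p$. He asked whether height $p+O(1)$ is possible.

Gajarský, Pilipczuk, Sokołowski, Stamoulis and Toruńczyk [GPSST] extended elementary tractability to all classes of bounded elementary tree rank. They also showed that a *subgraph-closed* elementarily fpt class has bounded tree rank, unless $\mathsf{FPT}=\mathsf{AW}[*]$. Classes of bounded tree rank are sparse.

For dense graphs, Pilipczuk and Toruńczyk conjectured that a hereditary class is elementarily fpt if and only if it has bounded rank. The authors of [GPSST] suggest that an elementary variant of rank may be needed, but report no counterexample. They list three known dense cases: transductions of classes of bounded treedepth, bounded degree, and bounded pathwidth. They leave transductions of classes of bounded elementary tree rank open.

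It was also conjectured that the classes of bounded rank are exactly the transductions of classes of bounded tree rank; see Gajarský and McCarty [GM], who treat interpretations of tree rank 2. The recent algorithm for all monadically dependent classes [DMT26] covers trees, so it cannot be elementary unless $\mathsf{FPT}=\mathsf{AW}[*]$ [FG].

### New results

**Theorem A.**

1. *Every class of bounded elementary rank is elementarily fpt.*
2. *If $\mathsf{FPT}\ne\mathsf{AW}[*]$, every hereditary elementarily fpt class has bounded rank.*
3. *If $\mathsf{FPT}\ne\mathsf{AW}[*]$, some subgraph-closed class of bounded rank is not elementarily fpt.*

Thus the hardness half of the Pilipczuk–Toruńczyk conjecture holds as stated. The algorithmic half holds with elementary rank, and fails without this correction. As in [GPSST], we do not classify the classes whose rank is bounded but not elementarily bounded.

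**Theorem B.** *The following are equivalent for a graph class $\mathcal C$, both with and without the word "elementary".*

1. *$\mathcal C$ has bounded (elementary) rank.*
2. *$\mathcal C$ is transducible from a class of bounded (elementary) tree rank.*
3. *There are a class $\mathcal D$ of bounded (elementary) tree rank, an interpretation $I$, and an $O(n^4)$-time algorithm that maps each $G\in\mathcal C$ to some $H\in\mathcal D$ with $I(H)=G$.*

Finally, we answer Lampis's question. The optimal height is exactly $p+1$.

**Theorem C.** *Fix $p\ge1$.*

1. *A sentence $\varphi$ of quantifier rank $q\geq 1$ can be decided on $n$-vertex graphs of pathwidth at most $p$ in time*
$$\exp_{p+1}(O_p(q))\cdot|\varphi|+O_p(n).$$
2. *If $\mathsf{FPT}\ne\mathsf{AW}[*]$, there is $\varepsilon>0$ such that no algorithm does this in time $\exp_{p+1}(\varepsilon|\varphi|)\,n^{O(1)}$, even on uncoloured forests of pathwidth at most $p$.*

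The main step towards Theorems A(1) and B is that bounded rank implies linear neighbourhood complexity (Section 3). This makes a sparsification theorem of Dreier, Gajarský and Pilipczuk applicable. Theorem C uses no stability theory and is proved in Sections 4, 6 and 7.

## 2. Preliminaries

A *coloured* graph has finitely many unary predicates; equivalently, each vertex has one of finitely many colours. An *interpretation* defines a new vertex set and a new edge relation by formulas in one and two variables. A *transduction* makes a fixed number of linked copies of a graph, colours them arbitrarily, and applies an interpretation.

A fixed number of colours can be removed by attaching $c+1$ pendant leaves to each vertex of colour $c\ge1$. This increases formula lengths only linearly.

A *half-graph of order $n$* in a graph consists of distinct vertices $a_1,\dots,a_n,b_1,\dots,b_n$ such that $a_ib_j$ is an edge exactly when $i\le j$. A class is *monadically stable* if no class transducible from it has half-graphs of every order. It has *linear neighbourhood complexity* if $|\{N(v)\cap A:v\in V(G)\}|=O(|A|)$ for all its graphs $G$ and all nonempty $A\subseteq V(G)$.

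We use the following results.

**Fact 1** [GPSST]. (a) Classes of bounded elementary tree rank are elementarily fpt.

(b) Given $r$ and $b$, say that the empty graph has *order* $0$. Say that $G$ has order at most $e+1$ if, from every induced radius-$r$ ball of $G$, one can delete at most $b$ vertices to obtain a graph of order at most $e$. If $\mathcal C$ has bounded (elementary) tree rank, there are $e$ and an (elementary) function $g$ such that, for every $r$, all graphs in $\mathcal C$ have order at most $e$ with $b=g(r)$.

**Fact 2** [DGP, Theorem 1]. Suppose that $\mathcal C$ is monadically stable and that every class transducible from it has linear neighbourhood complexity. Then there are a class $\mathcal D$ of bounded expansion transducible from $\mathcal C$, an interpretation $I$, and an $O(n^4)$-time algorithm that maps $G\in\mathcal C$ to a coloured $H\in\mathcal D$ with $I(H)=G$.

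**Fact 3** [DMT24]. Model checking is $\mathsf{AW}[*]$-hard on every hereditary class that transduces all graphs. This includes the classical case of the class of all graphs.

**Fact 4** [NOPRS, BS]. Suppose that $\mathcal C$ does not transduce all graphs and that its half-graphs have bounded order. Then no formula has the order property on colourings of graphs in $\mathcal C$.

### Hierarchies

A *$(d,m)$-hierarchy* in a coloured graph consists of distinct vertices $v_s$, for $s\in[m]^d$, and formulas $\eta_1,\dots,\eta_d$ such that
$$\eta_i(v_s,v_t)\iff s|i=t|i .$$
Here $s|i$ is the prefix of length $i$.

We use the following pigeonhole principle, proved bottom-up: if the leaves of $T_{d,tm}$ receive $t$ colours, then some subtree $T_{d,m}$ has all its leaves of one colour.

**Lemma 1.** *A class has bounded (elementary) rank if and only if, for some $d$, every $(d,m)$-hierarchy in its coloured graphs has $m$ bounded by an (elementary) function of the length of the formulas. Both properties are preserved by transductions.*

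*Proof.* If $\psi$ draws $T_{d,m}$, mark the levels of the tree. Its leaves then form a $(d,m)$-hierarchy with formulas of length $O_d(|\psi|)$.

Conversely, take a $(d,m+1)$-hierarchy. Represent a node $s\in[m]^i$ by the vertex whose index is $s$ padded with entries $m+1$, and mark this vertex with $i$. A level-$i$ node and a level-$(i+1)$ node are adjacent exactly when $\eta_i$ holds, where $\eta_0$ is always true. This draws $T_{d,m}$.

Finally, consider a $(d,tm)$-hierarchy in the output of a fixed transduction with $t$ copies. It contains a $(d,m)$-hierarchy within one copy. Translating its formulas back to the input graph increases their length at most exponentially. ∎

## 3. Bounded rank implies linear neighbourhood complexity

A *limit* of $\mathcal C$ is a monster model $\mathfrak U$ of the theory of an ultraproduct of coloured graphs from $\mathcal C$, in a fixed finite language. Every sentence true in $\mathfrak U$ is true in one of those graphs. Hence finite induced subgraphs of $\mathfrak U$ occur in graphs of $\mathcal C$. So do finite hierarchies and drawings, provided that all additional predicates are *finite* sets. Parameters can be named by singleton predicates.

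We write $A\perp_C B$ for forking independence. We use basic stability theory as in [P, Chapter 1]: the forking calculus, stationarity over models, stable embeddedness, canonical bases and ranks. Models and base sets are small.

Suppose that $\mathfrak U$ is stable and $M$ is a model. For $u,v\notin M$, let $g_M(u,v)$ be the truth value of adjacency between realisations of $\operatorname{tp}(u/M)$ and $\operatorname{tp}(v/M)$ that are independent over $M$. By stationarity this is well defined and symmetric. Define a graph $F_M$ on $\mathfrak U\setminus M$ by joining distinct $u,v$ when $E(u,v)\ne g_M(u,v)$.

The next lemma is essentially due to Baldwin and Shelah [BS]; for the description by components, see Przybyszewski and Toruńczyk [PT]. We include a proof that uses only finite predicates.

**Lemma 2.** *Let $\mathfrak U$ be a stable limit of a class that does not transduce all graphs.*

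*(a) For a model $M$, we have $A\perp_M B$ if and only if no component of $F_M$ meets both $A$ and $B$.*

*(b) Let $D\subseteq\mathfrak U^{eq}$ and let $a,b,c$ be vertices. If $a\perp_D b$, then $ac\perp_D b$ or $a\perp_D bc$. In particular, dependence over $D$ is transitive on vertices.*

*Proof.* We first prove transitivity over $M$. Suppose that $a\perp_M b$, while $c$ depends on each of $a$ and $b$. Choose formulas $\alpha(x,a)$ and $\beta(x,b)$, with further parameters in $M$, that hold of $c$ and fork over $M$.

Take copies $a_1,\dots,a_n$ of $a$ and $b_1,\dots,b_n$ of $b$, all independent over $M$. By stationarity, we can choose $c_{ij}$ with $a_ib_jc_{ij}\equiv_M abc$, independent over $Ma_ib_j$ from all these copies. Then $c_{ij}\perp_M a_{i'}$ for $i'\ne i$. Hence $\alpha(c_{ij},a_{i'})$ holds exactly when $i=i'$. Likewise, $\beta(c_{ij},b_{j'})$ holds exactly when $j=j'$. By marking a subset of the $c_{ij}$, one formula draws every bipartite graph. The class therefore transduces all graphs, a contradiction.

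(a) The ends of an $F_M$-edge are dependent. By transitivity, so are any two vertices of one component. This proves the forward implication.

Conversely, suppose that no component meets both finite tuples $\bar a$ and $\bar b$. Let $X$ be the union of the components meeting $\bar a$. Choose $\sigma\in\operatorname{Aut}(\mathfrak U/M)$ with $\sigma\bar a\perp_M\bar a\bar b$. Then $\sigma X$ is a union of components disjoint from $X$ and from $\bar b$.

Consider the permutation that acts as $\sigma$ on $X$, as $\sigma^{-1}$ on $\sigma X$, and as the identity elsewhere. It preserves $F_M$ and all 1-types over $M$. Hence it preserves colours and adjacency, so it is an automorphism. It fixes $M\bar b$ and sends $\bar a$ to $\sigma\bar a$. Thus $\bar a\perp_M\bar b$. The case of infinite sets follows by finite character.

(b) Choose $M$ with $D\subseteq M^{eq}$ and $abc\perp_D M$. For subtuples of $abc$, independence over $D$ and over $M$ coincide. The component of $c$, if there is one, contains at most one of $a,b$. Apply (a). ∎

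**Lemma 3.** *If $\mathcal C$ has bounded rank, then every limit $\mathfrak U$ is stable, and there is a finite bound on the $U$-ranks of its 1-types.*

*Proof.* Let $d$ be as in Lemma 1. For a formula $\phi(x,\bar y)$ and a unary predicate $P$, write
$$x\sim_{\phi,P}x'\quad\text{for}\quad\forall\bar y\in P\ \bigl(\phi(x,\bar y)\leftrightarrow\phi(x',\bar y)\bigr).$$

Suppose that $\mathfrak U$ is unstable. There are then a formula $\phi(x,\bar y)$, with $x$ a single variable, and an indiscernible sequence $(a_i\bar b_i)_{i\in\mathbb Q}$ such that $\phi(a_i,\bar b_j)$ holds exactly when $i<j$. Let $P_i$ consist of the entries of the tuples $\bar b_{j+1/2}$, where $j\in[m^d]$ is a multiple of $m^{d-i}$. By indiscernibility, $\sim_{\phi,P_i}$ partitions $a_1,\dots,a_{m^d}$ into intervals of length $m^{d-i}$. This gives $(d,m)$-hierarchies for all $m$ with fixed formulas, a contradiction.

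Now suppose that some 1-type has $U$-rank at least $d$. Then there are models $M_0\subseteq\dots\subseteq M_d$ and a vertex $b$ with $b\not\perp_{M_{i-1}}M_i$ for all $i\in[d]$. Choose $\phi_i(x,\bar m_i)\in\operatorname{tp}(b/M_i)$ that forks over $M_{i-1}$.

For $s\in[m]^{\le d}$, in order of increasing length, choose an elementary map $f_s$ on $M_{|s|}$, with image $M^s$. Start with the identity. If $s^-$ is the parent of $s$, require that $f_s$ extends $f_{s^-}$ and that $M^s$ is independent over $M^{s^-}$ from all earlier images. Put $N_i=\bigcup_{|s|\le i}M^s$. For $s\in[m]^d$, let $b_s$ realise the nonforking extension of $f_s(\operatorname{tp}(b/M_d))$ to $N_d$.

By transitivity of independence and downward induction on $i$,
$$b_s\perp_{M^{s|i}}N_i. \tag{1}$$
Let $P_i\subseteq N_i$ consist of the entries of all $f_t(\bar m_i)$ with $|t|=i$.

If $s|i=t|i$, then $b_s$ and $b_t$ have the same type over $M^{s|i}$. By (1) and stationarity, they have the same type over $N_i$. Hence $b_s\sim_{\phi_i,P_i}b_t$.

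If $s$ and $t$ first differ at position $i$, then $M^{t|i}$ and $M^{s|i}$ are independent over $M^{s|i-1}$. Together with (1), this gives $b_t\perp_{M^{s|i-1}}M^{s|i}$. So $b_t$ fails the forking formula $\phi_i(x,f_{s|i}(\bar m_i))$, whereas $b_s$ satisfies it.

Consequently, the formulas $\eta_i=\bigwedge_{j\le i}(x\sim_{\phi_j,P_j}x')$ define a $(d,m)$-hierarchy. They do not depend on $m$, a contradiction. ∎

The next lemma is the key step. Its first half is an instance of the principle that trivial theories of finite rank are one-based [Go]; we prove it directly.

**Lemma 4.** *Let $\mathfrak U$ be a limit of a class of bounded rank. If a vertex $b$ is algebraic over a nonempty vertex set $A$, then it is algebraic over a single element of $A$.*

*Proof.* It suffices to show that $b\in\operatorname{acl}(Caa')$ implies $b\in\operatorname{acl}(Ca)$ or $b\in\operatorname{acl}(Ca')$. Put
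$$D=\operatorname{acl}^{eq}(Ca)\cap\operatorname{acl}^{eq}(Ca').$$
We claim that $a\perp_D a'$.

Set $x_0=a$ and $x_1=a'$. For $n\ge1$, choose $x_{n+1}\equiv_{Dx_n}x_{n-1}$ with $x_{n+1}\perp_{Dx_n}x_0$. Every pair $(x_n,x_{n+1})$ is conjugate over $D$ to $(a,a')$ or $(a',a)$. Therefore
$$\operatorname{acl}^{eq}(Dx_n)\cap\operatorname{acl}^{eq}(Dx_{n+1})=D. \tag{2}$$
For $n\ge1$ we also have
$$U(x_0/Dx_n)=U(x_0/Dx_nx_{n+1})\le U(x_0/Dx_{n+1}).$$
By Lemma 3, equality holds for some $n\ge1$. The strong type of $x_0$ over $Dx_nx_{n+1}$ then forks over neither $Dx_n$ nor $Dx_{n+1}$. By (2), its canonical base lies in $D$. Thus $x_0\perp_Dx_n$.

If $a$ and $a'$ were dependent over $D$, all consecutive pairs would be dependent. Lemma 2(b) would then make $x_0$ and $x_n$ dependent. This proves the claim.

By Lemma 2(b) and symmetry, we may assume that $ab\perp_Da'$. Then $b\perp_{Da}a'$. Since $b\in\operatorname{acl}(Daa')$, it follows that $b\in\operatorname{acl}^{eq}(Da)=\operatorname{acl}^{eq}(Ca)$. ∎

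**Proposition 5.** *Every class of bounded rank has linear neighbourhood complexity.*

*Proof.* Otherwise there are graphs $G_n$ in the class and nonempty vertex sets $A_n,B_n$ such that $|B_n|>n|A_n|$ and the vertices of $B_n$ have distinct neighbourhoods in $A_n$. Let $(\mathfrak U,A,B)$ be a limit obtained from a nonprincipal ultraproduct of the structures $(G_n,A_n,B_n)$.

Let $b\in B$. By stable embeddedness, $N(b)\cap A$ is definable with parameters from $A$. As $b$ is the only element of $B$ with this neighbourhood, it is definable over $A$. By Lemma 4, it is algebraic over one element of $A$.

By compactness, there are a single formula $\theta(x,y)$ and a number $k$ such that $\mathfrak U$ satisfies
$$\forall y\,\exists^{\le k}x\ \theta(x,y)\qquad\text{and}\qquad\forall x\in B\ \exists y\in A\ \theta(x,y).$$
Hence $|B_n|\le k|A_n|$ for infinitely many $n$, a contradiction. ∎

## 4. A locality lemma

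We need a locality lemma with radius $2^{O(q)}$ in which the quantifier rank grows only linearly. For related rank-preserving theorems, see [GS].

Write $\operatorname{tp}_q(G,\bar a)$ for the rank-$q$ type of a tuple in a coloured graph, and $N_r(\bar a)$ for the set of vertices within distance $r$ of $\bar a$. We use *local types*, as in [GPPT, DMS]. The type $\operatorname{lt}_0(G,\bar a)$ is the atomic type. The type $\operatorname{lt}_{j+1}(G,\bar a)$ consists of the atomic type and the set
$$\{\operatorname{lt}_j(G,\bar ac):c\in N_{2^j}(\bar a)\}.$$
They have the following standard properties.

* **(L1)** $\operatorname{lt}_j(G,\bar a)$ determines all distances up to $2^j$ between entries. It also determines the local types of rank at most $j$ of all subtuples.
* **(L2)** If $\operatorname{dist}(\bar a,\bar b)>2^j$, then $\operatorname{lt}_j(G,\bar a\bar b)$ is determined by $\operatorname{lt}_j(G,\bar a)$ and $\operatorname{lt}_j(G,\bar b)$.
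* **(L3)** If $W\supseteq N_{2^j}(\bar a)$, then $\operatorname{lt}_j(G,\bar a)=\operatorname{lt}_j(G[W],\bar a)$, and this is determined by $\operatorname{tp}_j(G[W],\bar a)$.

Each follows by induction on $j$. For distances, choose a midpoint. For (L2), a vertex within $2^{j-1}$ of one tuple is farther than $2^{j-1}$ from the other. For (L3), the successive radii sum to less than $2^j$, and distance at most $2^i$ is expressible with quantifier rank $i$.

Let $\tau$ be a rank-$j$ local type of one vertex. Join two vertices of type $\tau$ if their distance is at most $2^{j+1}$, and call the resulting components *$\tau$-clusters*. The *$(q,K)$-census* of $G$ records the number of $\tau$-clusters, truncated at $K$, for every $\tau$ of rank at most $3q$.

**Lemma 6.** *If $K\ge|\bar a|+q$, then $\operatorname{tp}_q(G,\bar a)$ is determined by $\operatorname{lt}_{3q}(G,\bar a)$ and the $(q,K)$-census of $G$.*

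*Proof.* Let $G$ and $G'$ have the same census. In the Ehrenfeucht–Fraïssé game, Duplicator keeps the local types of rank $3i$ equal when $i$ rounds remain.

Consider one round. The current tuples $\bar a,\bar b$ have length less than $K$ and equal local types of rank $j+3$, where $j=3(i-1)$. Put $\rho=2^j$. By symmetry, Spoiler plays $c$ in $G$.

If $c\in N_{4\rho}(\bar a)$, the definition of local types provides an answer. Otherwise, let $X\subseteq V(G)$ and $X'\subseteq V(G')$ be the sets of vertices of type $\operatorname{lt}_j(G,c)$. By (L2), any vertex of $X'\setminus N_\rho(\bar b)$ is an answer. Suppose, for a contradiction, that $X'\subseteq N_\rho(\bar b)$.

Every $x\in X\cap N_{4\rho}(\bar a)$ has a counterpart $x'\in X'$ with $\operatorname{lt}_{j+2}(G,\bar ax)=\operatorname{lt}_{j+2}(G',\bar bx')$. By (L1), $x\in N_\rho(\bar a)$. Hence $X_0=X\cap N_\rho(\bar a)$ is a union of clusters.

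Form a graph on those indices $s$ for which $N_\rho(a_s)$ meets $X$. Join $s$ and $t$ if some $x\in X\cap N_\rho(a_s)$ and $y\in X\cap N_\rho(a_t)$ are at distance at most $2\rho$. The components of this graph correspond bijectively to the clusters in $X_0$. By two steps of the definition and (L1), the graph is determined by $\operatorname{lt}_{j+3}(G,\bar a)$.

Thus $X_0$ and $X'$ have the same number of clusters, and this number is less than $K$. Since $c\in X\setminus X_0$, the set $X$ has more clusters than $X'$. This contradicts equality of the censuses. ∎

We also use the usual *deletion rule*. Let $S$ be an enumerated set of vertices of $H$. Let $H^*$ be $H-S$, with each vertex coloured by its old colour and its neighbourhood in $S$. Then rank-$q$ types in $H$, even with the vertices of $S$ named, are determined by the corresponding rank-$q$ types in $H^*$ and the enumerated coloured graph $H[S]$.

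## 5. Proofs of Theorems B and A(1)

**B(1) implies B(3).** By Lemma 1, every class transducible from $\mathcal C$ has bounded rank. By Lemma 3 and Proposition 5, each such class has half-graphs of bounded order and linear neighbourhood complexity. So Fact 2 applies.

Replace the colours of the resulting graphs by pendant leaves. The new class $\mathcal D$ still has bounded expansion and is transducible from $\mathcal C$. By Lemma 1, it has bounded (elementary) rank.

Graphs in a class of bounded expansion have proper colourings with boundedly many colours in which any two colour classes induce a star forest [NO]. In such a colouring, every edge has an end $u$ such that the other end is the only neighbour of $u$ with its colour. Thus any set of edges is definable by one fixed formula: mark $u$ with that colour when the edge is selected.

Consequently, if a graph of $\mathcal D$ contains a $({\le}r)$-subdivision of $T_{d,m}$, then a formula of length $O(r+1)$ draws $T_{d,m}$ in it. So $\mathcal D$ has bounded (elementary) tree rank.

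**B(3) implies B(2).** This is immediate.

**B(2) implies B(1).** By Lemma 1, it suffices to treat a class of bounded (elementary) tree rank. We prove the following by induction on $e$, with order as in Fact 1(b).

> Let $r\ge2^{3^eq+1}$. For $c$-coloured graphs of order at most $e$, both of the following are bounded by an elementary function of $q+c+b$ that depends only on $e$: the number of rank-$q$ types of graphs, and the value of $m$ in any $(e+1,m)$-hierarchy with formulas of quantifier rank at most $q$.

The case $e=0$ is trivial. Let $G$ have order at most $e+1$, and put $R=2^{3q}$, so that $r\ge2R$.

For a vertex $v$, apply the deletion rule to $N_r(v)$ and its set of at most $b$ deleted vertices. Use additional colours to mark $v$ and its neighbours. By (L3) and the induction hypothesis for $3q$, there is an elementary bound $L$ on the number of possible local vertex types of rank at most $3q$. By Lemma 6, there are at most $(q+1)^L$ rank-$q$ types of graphs.

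Now take an $(e+2,m)$-hierarchy in $G$ with $m\ge2L$. Pass to a subhierarchy with branching $\lfloor m/L\rfloor$ whose vertices all have the same local type of rank $3q$. By (L2) and Lemma 6, $\eta_1$ has one truth value on all its pairs at distance greater than $R$.

If that value is false, the first $\eta_1$-class lies within distance $R$ of any of its own vertices. If it is true, the first class lies within distance $R$ of any vertex of the second class. In both cases the first class lies in some $N_R(w)$.

Apply the deletion rule to $N_r(w)$, obtaining a graph $H^*$ of order at most $e$. Discard the at most $b$ top-level branches of the first class that contain deleted vertices. By Lemma 6 and (L3), the formulas $\eta_2,\dots,\eta_{e+2}$ agree on the remaining vertices with rank-$3q$ formulas in $H^*$. The induction hypothesis therefore bounds $\lfloor m/L\rfloor-b$. This completes the induction.

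For formulas of length $k$, take $q=k$, $c=2^k$, $r=2^{3^ek+1}$ and $b=g(r)$. Lemma 1 completes the proof of Theorem B. ∎

**Proof of Theorem A(1).** Compute $H$ as in B(3), translate $\varphi$ through $I$, and apply Fact 1(a). ∎

## 6. The upper bound for pathwidth

**Lemma 7.** *Fix $p\ge0$ and $\gamma$, and let $q\ge1$ and $c,r\le2^{\gamma q}$. Consider the pairs $(H,\bar a)$ in which $H$ is $c$-coloured and has pathwidth at most $p$, $|\bar a|\le\gamma$, and $V(H)=N_r(\bar a)$. With constants depending only on $p$ and $\gamma$:*

*(a) there are at most $\exp_{p+1}(O(q))$ types $\operatorname{tp}_q(H,\bar a)$;*

*(b) if $p\ge1$, each single such $H$ realises at most $\exp_p(O(q))$ types $\operatorname{tp}_q(H,v)$.*

*Proof.* We use induction on $p$, for all $\gamma$ at once. If $p=0$, then $H$ has at most $\gamma$ vertices, and (a) is clear.

Let $p\ge1$. The graph $H$ has at most $\gamma$ components, and every shortest path has at most $\gamma(2r+1)$ vertices. In each component, take a path decomposition of width at most $p$ with nonempty bags, and a shortest path from its first bag to its last. This path meets every bag. Let $S$ consist of these paths and $\bar a$. Then $|S|=2^{O(q)}$, and $H-S$ has pathwidth at most $p-1$.

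Since $H$ has no $K_{p+1,p+1}$ subgraph, at most $p\binom{|S|}{p+1}$ vertices outside $S$ have more than $p$ neighbours in $S$. So only $|S|^{O(1)}$ neighbourhoods in $S$ occur. Hence the graph $H^*$ from the deletion rule uses only $c'=2^{O(q)}$ colours. Rename them by numbers in $[c']$, and record their meanings in a table.

By induction and (L3), the $c'$-coloured graphs of pathwidth at most $p-1$ realise, in total, at most $L=\exp_p(O(q))$ local vertex types of rank at most $3q$. By Lemma 6, they have at most $(q+1)^L=\exp_{p+1}(O(q))$ rank-$q$ types.

The table and $(H[S],\bar a)$ can be described with $2^{O(q)}$ bits. They contribute a factor $\exp_2(O(q))$, which proves (a).

Within a fixed $H^*$, Lemma 6 says that $\operatorname{lt}_{3q}(H^*,v)$ determines $\operatorname{tp}_q(H^*,v)$. So $H$ realises at most $|S|+L$ rank-$q$ vertex types, which proves (b). ∎

Counting all possible censuses would cost one more exponential. We avoid this by counting only the types met along one decomposition.

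**Lemma 8.** *Let $B_1,\dots,B_\ell$ be a path decomposition of $G$ of width at most $p$, where $p\ge1$. Put $G_i=G[B_1\cup\dots\cup B_i]$, and let $\bar b_i$ enumerate $B_i$. Then the types $\operatorname{tp}_q(G_i,\bar b_i)$ take at most $\exp_{p+1}(O_p(q))$ distinct values.*

*Proof.* Put $R=2^{3q}$ and $K=p+1+q$. By Lemma 7(a) and (L3), there are $\exp_{p+1}(O(q))$ possibilities for $\operatorname{lt}_{3q}(G_i,\bar b_i)$. For the same reason, the census has $L=\exp_{p+1}(O(q))$ relevant coordinates. By Lemma 6, it remains to count the censuses of the $G_i$.

Call a vertex of $G_i$ *settled* if its distance in $G_i$ from $B_i$ exceeds $3R$. Later vertices attach to $G_i$ only at $B_i$, and later bags meet $G_i$ only within $B_i$. So a settled vertex stays settled, and its radius-$3R$ ball never changes.

Call a cluster *closed* if all its vertices are settled, and *open* otherwise. By (L3), a closed $\tau$-cluster remains a closed $\tau$-cluster in every later prefix. The vector of closed-cluster counts, truncated at $K$, is therefore coordinatewise nondecreasing. It takes at most $KL+1$ values.

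Every open cluster has a vertex in $N_{3R}(B_i)$. Apply Lemma 7(b), with rank $3q$, to $G_i[N_{4R}(B_i)]$. By (L3), for each $i$ at most $J=\exp_p(O(q))$ local types have an open cluster. So the truncated vector of open-cluster counts has at most
$$(KL+1)^J=\exp_{p+1}(O(q))$$
possible values. The two vectors determine the census. ∎

**Proof of Theorem C(1).** We work on a word RAM. In time $O_p(n)$, compute a path decomposition of width at most $p$ [B]. Arrange that its first and last bags are empty and that consecutive bags differ in one vertex.

This expresses $G$ as a sequence of $2n$ operations on graphs with at most $p+1$ ordered terminals. An operation either adds a new terminal adjacent to specified terminals, or makes a terminal an ordinary vertex. There are $O_p(1)$ operations. Each preserves equality of rank-$q$ types.

Scan the sequence, maintaining a list of pairwise inequivalent representatives, a table of known transitions, and a representative of the current prefix. Start with the empty graph. If the next transition is known, follow it in constant time. Otherwise, apply the operation to the current representative and compare the result with all stored representatives by solving the $q$-round Ehrenfeucht–Fraïssé game. Store the result if it is new, and record the transition.

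Every stored graph has the type of a prefix. By Lemma 8, at most $N=\exp_{p+1}(O_p(q))$ graphs are stored. Each has at most $N$ vertices, since it arises from an earlier stored graph by one operation. There are $O_p(N)$ new transitions, and together they cost $N^{O(q)}$ time.

Finally, evaluate $\varphi$ on the representative of the whole graph in time $|\varphi|N^{O(q)}$. Since $N^{O(q)}=\exp_{p+1}(O_p(q))$, the bound follows. ∎

## 7. Lower bounds for forests

We adapt the succinct encoding of numbers used by Frick and Grohe [FG]. Let $G$ be an arbitrary graph on $\{0,\dots,n-1\}$, with $n$ large, and let $\varphi$ be a sentence.

Suppose that we have coloured rooted trees $I_0(a)$ for $0\le a<M$, and a formula $\mathrm{eq}_0(x,y)$ that tests whether two roots encode the same number. For $a<\exp_{i+1}(M)$, let $I_{i+1}(a)$ consist of a new root joined to a copy of $I_i(e)$ for each position $e$ of a 1 in the binary expansion of $a$. Colour roots by their level.

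The formula $\mathrm{eq}_{i+1}(x,y)$ says that every level-$i$ root adjacent to $x$ is $\mathrm{eq}_i$-equivalent to one adjacent to $y$, and conversely.

Fix a level $t$ with $\exp_t(M)\ge n$. Build a forest with a marked copy of $I_t(a)$ for every vertex $a$. For every edge $ab$, add further copies of $I_t(a)$ and $I_t(b)$ with their roots joined. On the marked roots, adjacency in $G$ is defined by a formula $E^*$ of length $O_t(|\mathrm{eq}_0|)$.

We can translate $\varphi$ using only one occurrence of $E^*$. Put $\varphi$ in prenex form, with variables $x_1,\dots,x_k$ ranging over marked roots. In front of the matrix, existentially quantify new variables $z$ and $y_{ij}$. Replace each $E(x_i,x_j)$ by $y_{ij}=z$, and conjoin
$$\forall u,v,y\ \Bigl(\bigvee_{i,j}(u,v,y)=(x_i,x_j,y_{ij})\ \to\ \bigl(E^*(u,v)\leftrightarrow y=z\bigr)\Bigr).$$
For some computable $g$, the resulting sentence has length at most
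$$g(|\varphi|)+O_t(|\mathrm{eq}_0|). \tag{3}$$

**Proof of Theorem C(2).** Take $t=p-1$ and $M=\exp_2(m)$, where $m$ is least with $\exp_{p+1}(m)\ge n$. Let $I_0(a)$ be a path on $2^m=O(\log n)$ vertices, rooted at one end. Its colours record the bits of $a$ and the positions modulo 3, so the successor relation is definable.

Let $\sigma_0(x,y,x',y')$ say that both pairs are equal pairs or both are successor pairs. Define $\sigma_{i+1}(x,y,x',y')$ as
$$\exists z,z'\ \forall u,v,u',v'\ \Bigl((u,v,u',v')\in\{(x,z,x',z'),(z,y,z',y')\}\to\sigma_i(u,v,u',v')\Bigr).$$
Then $\sigma_m$ says that $y$ and $y'$ are reached from $x$ and $x'$ by the same number, at most $2^m$, of successor steps. Reusing variables, it has length $O(m)$. Comparing the bits at all such positions gives a formula $\mathrm{eq}_0$ of length $O(m)$.

Replace the colours by pendant leaves. The forest can be built in polynomial time.

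A tree has pathwidth at most $s\ge1$ if deleting some path leaves pathwidth at most $s-1$. Hence $I_i(a)$, including its pendant leaves, has pathwidth at most $i+1$. In an edge gadget, delete the two roots if $p\ge2$, and the two joined paths if $p=1$. So the whole forest has pathwidth at most $p$.

By (3), after adjusting $g$, the sentence has length at most $g(|\varphi|)+Cm$, where $C$ depends only on $p$. Put $\varepsilon=1/(4C)$. For $m\ge2$,
$$\exp_{p+1}\bigl(\varepsilon(g(|\varphi|)+Cm)\bigr)\le\exp_{p+1}(2\varepsilon g(|\varphi|))+\exp_{p+1}(m/2),$$
and the last term is less than $n$. The supposed algorithm would make model checking fixed-parameter tractable on all graphs, contradicting Fact 3. ∎

**Lemma 9.** *Assume $\mathsf{FPT}\ne\mathsf{AW}[*]$. For every $h$ there are $D$ and $k$ such that model checking on $k$-coloured rooted forests with at most $D$ levels has no $\exp_h(O(|\varphi|))\,n^{O(1)}$-time algorithm.*

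*Proof.* Take $t=h+1$, and let $M$ be least with $\exp_{h+1}(M)\ge n$. Let $I_0(a)$ be a star with $a$ leaves, so that $|\mathrm{eq}_0|=M^{O(1)}$. The height and the number of colours depend only on $h$. For large $n$,
$$\exp_h(M^{O(1)})\le\exp_{h+1}(M-1)<n.$$
Conclude from (3) as before. ∎

**Proof of Theorem A(3).** For an $n$-vertex graph $G$, let $G^\circ$ be obtained by subdividing each edge $s=\log^*n$ times and attaching three leaves to each original vertex. Let $\mathcal C$ consist of all subgraphs of the graphs $G^\circ$.

Fix $r$. In all but finitely many $G^\circ$, vertices of degree at least three are pairwise at distance greater than $r+1$. Such graphs contain no $({\le}r)$-subdivision of $T_{2,3}$. Thus $\mathcal C$ has bounded tree rank, and hence bounded rank by Theorem B.

A sentence $\varphi$ about $G$ translates to a sentence about $G^\circ$ of length at most $C|\varphi|s$. For every fixed $h$,
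$$\exp_h(C|\varphi|s)\le\exp_h(C^2|\varphi|^2)+\exp_h(s^2),\qquad \exp_h(s^2)=O(n).$$
An elementary algorithm for $\mathcal C$ would therefore give $\mathsf{FPT}=\mathsf{AW}[*]$. ∎

## 8. Hardness for hereditary classes

We prove Theorem A(2). Let $\mathcal C$ be hereditary and of unbounded rank. By Fact 3, we may assume that it does not transduce all graphs. By Lemma 9, it suffices to prove the following.

**Proposition 10.** *For all fixed $D$ and $k$, model checking on $k$-coloured rooted forests with at most $D$ levels reduces in polynomial time to model checking on uncoloured graphs from $\mathcal C$, with a linear increase in formula length.*

Unbounded rank alone provides only coloured witnesses, with no control over their size. We must construct small witnesses and decode them without colours.

### 8.1 Classes with large half-graphs

Suppose that $\mathcal C$ has half-graphs of every order. By Ramsey's theorem, we may assume that each side is a clique or an independent set, with the same choices for all orders. If both sides are cliques, pass to the class of complements and reindex. So we may assume that one side is independent.

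Let $w_1\dots w_n$ be a word over a fixed alphabet of positive integers. From a large half-graph, take an induced subgraph with sets $A_i$ of size $2+w_i$ on one side and sets $B_i$ of size $2$ on the other. Choose them so that $A_i$ is complete to $B_j$ for $i\le j$ and has no edges to $B_j$ otherwise.

These sets are exactly the twin classes. Two different sets on one side are distinguished by the other side. Vertices on opposite sides are distinguished by a vertex of $B_n$ if the $B$-side is independent, and by a vertex of $A_1$ otherwise.

Class sizes define the sides and the letters. Inclusion of neighbourhoods in the $B$-side defines the order. So fixed formulas recover the word.

Encode a forest by listing the depth and colour of its nodes in preorder. The parent of a node is the last preceding node of smaller depth. This proves Proposition 10 in this case.

From now on, half-graphs in $\mathcal C$ have bounded order. By Fact 4, all limits are stable, so Lemma 2 applies. Put $d=D+3$.

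### 8.2 A finite template

By Lemma 1, some fixed formulas define $(d,m)$-hierarchies for all $m$. Mark their vertices and pass to a limit $\mathfrak U$. On the marked set, $\eta_1,\dots,\eta_d$ are nested equivalence relations. Each $\eta_{i-1}$-class splits into infinitely many $\eta_i$-classes, where $\eta_0$ has one class.

Choose models $M_1\subseteq\dots\subseteq M_d$ and marked vertices $c_1,\dots,c_d$ successively, so that:

* the $\eta_i$-class of $c_i$ misses $M_i$;
* $c_i\in M_{i+1}$ and $\eta_i(c_i,c_{i+1})$ hold for $i<d$.

Let $X_i$ be the component of $c_i$ in $F_{M_i}$, and write $g_i=g_{M_i}$.

The formula defining the $\eta_i$-class of $c_i$ has no solution in $M_i$, so it forks over $M_i$. Hence $c_{i+1}\in X_i$.

Moreover, $X_{i+1}\subseteq X_i$. Indeed, for $u\notin X_i$, Lemma 2(a) gives
$$(M_{i+1}\cap X_i)\,c_{i+1}\ \perp_{M_i}\ (M_{i+1}\setminus X_i)\,u.$$
So $c_{i+1}\perp_{M_{i+1}}u$, and $u\notin X_{i+1}$.

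Automorphisms over $M_{i+1}$ preserve $X_i$, because they fix $M_i$ and $c_i$. Taking independent copies of $c_{i+1}$, we see that $X_{i+1}$ has infinitely many disjoint conjugates over $M_{i+1}$, all inside $X_i$.

Build a finite set $\Lambda\subseteq X_1$ of *labels*. Start with $\{c_1,\dots,c_d\}$. For $i=1,\dots,d$ in turn, add finitely many vertices of $X_i$ to make the current set $\Lambda\cap X_i$ connected in $F_{M_i}$. At the end, put $\Lambda_i=\Lambda\cap X_i$. The *level* of a label is the largest $i$ for which it lies in $\Lambda_i$. In particular, $c_i$ has level $i$.

Call distinct $\lambda,\mu\in\Lambda_i$ *$i$-linked* if the values
$$g_i(\lambda,\mu),\ \dots,\ g_l(\lambda,\mu),\ E(\lambda,\mu)$$
are not all equal, where $l$ is the smaller of their levels. For $j\ge i$, every $F_{M_j}$-edge within $\Lambda_j$ is an $i$-link. Labels added at a stage $j>i$ are joined to $c_j$ by such edges. Hence
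$$\Lambda_i\text{ is connected under $i$-links.} \tag{4}$$

Let $T$ be a rooted tree whose leaves all have depth $d$. Define an uncoloured graph $G(T)$ on the pairs $(t,\lambda)$ for which the depth of $t$ equals the level of $\lambda$. The adjacency of distinct vertices $(s,\lambda)$ and $(t,\mu)$ is:

* $E(\lambda,\mu)$, if $s$ and $t$ are comparable in the ancestor order;
* $g_i(\lambda,\mu)$, if their ancestors first differ at depth $i$.

The *block* $W_t$ consists of the vertices whose node lies in the subtree rooted at $t$.

**Lemma 11.** *If $T$ is finite, then $G(T)\in\mathcal C$.*

*Proof.* For $t$ of depth $i\ge1$, we embed $W_t$ as an induced subgraph of $\mathfrak U$ inside $X_i$, so that each vertex has the same type over $M_i$ as its label. We use downward induction on $i$.

Map $(t,\lambda)$ to $\lambda$. Using automorphisms over $M_{i+1}$, move the embedded blocks of the children into distinct conjugates of $X_{i+1}$ that avoid $\Lambda$. Adjacency between different child blocks is then given by $g_{i+1}$, as required.

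Let $\lambda$ have level $i$, and let $\mu'$ be the image of a vertex with label $\mu$ in a child block. If $\lambda\in M_{i+1}$, then $E(\lambda,\mu')=E(\lambda,\mu)$ by equality of types. Otherwise, the $F_{M_{i+1}}$-component of $\lambda$ contains neither $\mu$ nor $\mu'$, so both values equal $g_{i+1}(\lambda,\mu)$. This completes the induction.

Finally, place the depth-one blocks in distinct conjugates of $X_1$ over $M_1$. Thus $G(T)$ is an induced subgraph of $\mathfrak U$, and hence of a graph in the hereditary class $\mathcal C$. ∎

### 8.3 Recovering the tree without colours

Let $T_\infty$ be the tree of height $d$ with countably infinite branching, and put $H=G(T_\infty)$.

**Lemma 12.** *Let $t$ have depth $i-1$, where $1\le i<d$. Every automorphism of $H[W_t]$ permutes the blocks of the children of $t$.*

*Proof.* In this proof, "block" means the block of a child of $t$. Each block is infinite and contains all labels in $\Lambda_i$. The remaining vertices form a finite set $Z$. Adjacency between a vertex of $Z$ and a vertex $u\notin Z$ depends on $u$ only through its label $\lambda_u$.

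Define $F$ on $W_t\setminus Z$ by joining distinct $u,v$ when their adjacency differs from $g_i(\lambda_u,\lambda_v)$. There are no $F$-edges between blocks. If $\lambda$ and $\mu$ are $i$-linked, every vertex labelled $\lambda$ has an $F$-neighbour labelled $\mu$: choose its node so as to realise a value different from $g_i(\lambda,\mu)$. By (4), every vertex is within $F$-distance $|\Lambda|$ of the unique vertex labelled $c_i$ in its block. So the blocks are the components of $F$, and they have bounded diameter.

Write $u\approx v$ if $g_i(\lambda_u,\mu)=g_i(\lambda_v,\mu)$ for all $\mu\in\Lambda_i$. For any block containing neither vertex, this holds exactly when $u$ and $v$ have the same neighbours in that block.

The value $g_i(\lambda_u,\mu)$ is the majority of the adjacencies of $u$ to three vertices labelled $\mu$ in distinct blocks. So the finitely many $\approx$-classes are definable with parameters in $H[W_t]$. Therefore $F$ and each block are also definable with parameters.

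The graph $H[W_t]$ is interpretable, in the model-theoretic sense, in $T_\infty$. It is therefore $\omega$-stable. Its infinitely many blocks are disjoint and conjugate, so they have smaller Morley rank than the whole graph.

Fix an automorphism. Use primes for the images under it of $Z$, $F$, $\approx$, the labelling and the blocks. By the rank inequality,
$$\text{finitely many blocks, primed blocks and vertices cannot cover }W_t. \tag{5}$$

*Step 1: infinitely many blocks are also primed blocks.* Partition the vertices outside $Z\cup Z'$ into finitely many *cells* according to their label and primed label. Between two cells, possibly equal, $F$ and $F'$ either agree on all pairs or disagree on all pairs.

Call a block *exceptional* if it meets $Z'$, or meets a cell that meets only finitely many blocks. Define exceptional primed blocks symmetrically. There are finitely many of each. Call a vertex *ordinary* if it lies outside all of them and outside $Z\cup Z'$.

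Let $u$ be ordinary, and let $uv$ be an $F$-edge. Then $v\notin Z\cup Z'$, and its cell $Q$ meets infinitely many blocks. Let $P$ be the cell of $u$. Suppose that $F$ and $F'$ disagree between $P$ and $Q$. Any two vertices of $P$ then have a common $F'$-neighbour in $Q$, chosen in a block containing neither. So $P$ lies in one primed block. That primed block is exceptional, contrary to the choice of $u$.

Thus $uv$ is an $F'$-edge, and $v$ is ordinary. By symmetry and connectivity, the block of $u$ equals its primed block. By (5), there are infinitely many such *common* blocks.

*Step 2: $F$ and $F'$ agree outside $Z\cup Z'$.* Testing neighbourhoods in a common block shows that $\approx$ and $\approx'$ agree there. Given $u$ and $v$, choose $u_0\approx u$ and $v_0\approx v$ in distinct common blocks. Both $g_i(\lambda_u,\lambda_v)$ and $g_i(\lambda'_u,\lambda'_v)$ equal the adjacency of $u_0$ and $v_0$. This proves the claim.

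*Step 3: $Z=Z'$.* Suppose that $Z\setminus Z'$ is nonempty. Primed blocks are infinite and $F'$-connected, so there is an $F'$-edge $zu$ with $z\in Z\setminus Z'$ and $u\notin Z\cup Z'$. Choose $u_0$ with the same label as $u$ in a common block. Then $u$ and $u_0$ have the same adjacency to $z$, and $u\approx'u_0$. So $zu_0$ is an $F'$-edge. This is impossible, because a common block avoids $Z$.

Hence $Z\subseteq Z'$, and equality follows from $|Z|=|Z'|$. Thus $F=F'$, and the automorphism permutes the components of $F$. ∎

All blocks of one depth are conjugate under tree automorphisms. By Lemma 12 and induction, every automorphism of $H$ therefore preserves, for each $1\le i<d$, the relation "$x$ and $y$ lie in a common block of depth $i$".

The group $\operatorname{Aut}(T_\infty)$ acts on $H$ with finitely many orbits on tuples of each length. By the Ryll-Nardzewski theorem, these invariant relations are defined by formulas $\varepsilon_i(x,y)$ without colours or parameters.

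Choose $K$ exceeding their quantifier ranks by at least two. The same formulas work in $G(T)$ whenever every internal node of $T$ has at least $K$ children. Indeed, in the Ehrenfeucht–Fraïssé game between $G(T)$ and $H$, Duplicator preserves labels and an isomorphism between the ancestor closures of the pebbled nodes.

Let each vertex represent the deepest block of depth between $1$ and $d-1$ that contains it. Every such block is represented. Depth, equality and inclusion of the represented blocks are definable from the $\varepsilon_i$. So fixed formulas recover the nodes of $T$ at depths $1,\dots,d-1$, together with their ancestor order.

### 8.4 The reduction

Let $S$ be a $k$-coloured rooted forest with at most $D$ levels. Add a new root, so that the nodes of $S$ have depths in $[D]$. Fix a bijection $\langle\cdot,\cdot\rangle:[D]\times[k]\to[Dk]$.

To each node of $S$ with depth $i$ and colour $c$, attach a new path ending at depth $D+1$. Give its last node $K+\langle i,c\rangle$ children. Then, proceeding downwards, add children to every node of depth less than $d$ that has fewer than $K$, until it has $K$. The resulting tree $T$ has size $O(|S|)$.

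A node of depth $i$ belongs to $S$ and has colour $c$ exactly when it has a descendant at depth $D+1$ with $K+\langle i,c\rangle$ children. This condition uses only depths up to $D+2=d-1$. So fixed formulas recover $S$ from the uncoloured graph $G(T)$, and sentences translate with a linear increase in length.

By Lemma 11, $G(T)\in\mathcal C$. The template and the formulas are finite objects depending only on $\mathcal C$, $D$ and $k$, so the reduction runs in polynomial time. This proves Proposition 10 and Theorem A(2). ∎

## References

* **[B]** H. Bodlaender. A linear-time algorithm for finding tree-decompositions of small treewidth. *SIAM J. Comput.*, 1996.
* **[BS]** J. Baldwin, S. Shelah. Second-order quantifiers and the complexity of theories. *Notre Dame J. Formal Logic*, 1985.
* **[DGP]** J. Dreier, J. Gajarský, M. Pilipczuk. Efficient reversal of transductions of sparse graph classes. arXiv:2601.14906.
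* **[DMS]** J. Dreier, N. Mählmann, S. Siebertz. First-order model checking on structurally sparse graph classes. STOC 2023.
* **[DMT24]** J. Dreier, N. Mählmann, S. Toruńczyk. Flip-breakability: a combinatorial dichotomy for monadically dependent graph classes. STOC 2024.
* **[DMT26]** J. Dreier, N. Mählmann, S. Toruńczyk. First-order model checking on monadically dependent graph classes. arXiv:2611.08143.
* **[FG]** M. Frick, M. Grohe. The complexity of first-order and monadic second-order logic revisited. *Ann. Pure Appl. Logic*, 2004.
* **[GM]** J. Gajarský, R. McCarty. On classes of bounded tree rank, their interpretations, and efficient sparsification. arXiv:2404.18904.
* **[Go]** J. B. Goode. Some trivial considerations. *J. Symbolic Logic*, 1991.
* **[GPPT]** J. Gajarský, M. Pilipczuk, W. Przybyszewski, S. Toruńczyk. Twin-width and types. ICALP 2022.
* **[GPSST]** J. Gajarský, M. Pilipczuk, M. Sokołowski, G. Stamoulis, S. Toruńczyk. Elementary first-order model checking for sparse graphs. LICS 2024; *TheoretiCS*, 2026. arXiv:2401.16230.
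* **[GS]** M. Grohe, N. Schweikardt. A rank-preserving Gaifman normal form. arXiv:2606.11993.
* **[L]** M. Lampis. First order logic on pathwidth revisited again. *Log. Methods Comput. Sci.*, 2026. arXiv:2210.09899.
* **[NO]** J. Nešetřil, P. Ossona de Mendez. *Sparsity*. Springer, 2012.
* **[NOPRS]** J. Nešetřil, P. Ossona de Mendez, M. Pilipczuk, R. Rabinovich, S. Siebertz. Rankwidth meets stability. SODA 2021.
* **[P]** A. Pillay. *Geometric Stability Theory*. Oxford University Press, 1996.
* **[PT]** W. Przybyszewski, S. Toruńczyk. Flipping and forking. arXiv:2505.16745.
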